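\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\Sp{\mathbb S}
\def\h{\mathfrak h}\def\m{\mathfrak m}\def\fa{\mathfrak a}
\def\cC{\mathcal C}\def\cE{\mathcal E}\def\cK{\mathcal K}\def\eps{\varepsilon}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Res}{Res}

\title[Splitting the Chow ring in Kummer type]{Multiplicative Chow--K\"unneth decompositions on deformations of generalized Kummer varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $X$ be a projective deformation of a generalized Kummer variety of dimension $2n$. When $n+1$ is prime, we show that $X$ has a multiplicative Chow--K\"unneth decomposition, as predicted by Beauville's splitting principle. For every $n$ we show the same for the quotient of $X$ by its finite group of translations. In each dimension the possible exceptions have Picard number one and lie in finitely many families.
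\end{abstract}
\maketitle

\section{Introduction}

The aim of this note is to split the Chow ring of projective irreducible holomorphic symplectic varieties of $K_n(A)$-type, $n\ge2$. Chow groups and motives have rational coefficients. A Chow--K\"unneth decomposition $\h(X)=\bigoplus\h^i$ is \emph{multiplicative} \cite{SV} if the intersection product maps $\h^i\otimes\h^j$ to $\h^{i+j}$. The group $\Gamma=A[n+1]$ of translations of $K_n(A)$ acts on every deformation \cite{HT}, and we first treat the invariant part of the motive.

\begin{thm}\label{thm:quot}
For every $n\geq2$ there is an integer $d(n)$ with the following property. Let $X$ be of $K_n(A)$-type and carry a primitive ample class $H$ with $q(H)\ge d(n)$. Then $\h(X)^\Gamma=\h(X/\Gamma)$ has a multiplicative Chow--K\"unneth decomposition, with $c_i(X)\in CH^i(\h^{2i})$ for all $i$.
\end{thm}

The hypothesis holds for every projective $X$ of Picard number at least two. In Picard number one it leaves out finitely many moduli components in each dimension. When $n+1$ is prime we can also handle the rest of the motive.

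\begin{thm}\label{thm:prime}
If $n+1$ is prime, Theorem \ref{thm:quot} holds with $\h(X)$ in place of $\h(X)^\Gamma$.
\end{thm}

Setting $CH^i_{(s)}=CH^i(\h^{2i-s})$, we obtain the following.

\begin{cor}\label{cor}
Let $X$ be as in Theorem \ref{thm:quot}.
\begin{enumerate}
\item[(i)] The ring $CH^*(X)^\Gamma=\bigoplus CH^i_{(s)}$ is bigraded, and divisors and Chern classes have $s=0$. If $n+1$ is prime, the same holds for $CH^*(X)$.
\item[(ii)] If $n+1$ is prime, there is a $0$-cycle $o$ of degree one whose modified diagonal $\Gamma^{2n+1}(X,o)\in CH_{2n}(X^{2n+1})$ vanishes.
\end{enumerate}
\end{cor}

Part (i) is the multiplicative splitting which Beauville \cite{B07} proposed as the higher dimensional form of the results of \cite{BV} on $K3$ surfaces. Part (ii) is O'Grady's conjecture \cite{OG}, with a $0$-cycle as base point. We do not settle the components of small degree, or the non-invariant part when $n+1$ is composite. Nor do we prove that the resulting filtration has all the properties conjectured by Bloch and Beilinson.

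Mongardi and Pacienza \cite{MP} approached Beauville's principle for this deformation type by deforming uniruled divisors. The closest earlier result is that of Fu, Tian and Vial \cite{FTV}, who obtain a multiplicative decomposition for $K_n(A)$ itself (see also \cite{Fu}). These varieties fill only countably many divisors in moduli. The weak splitting property, which concerns divisors alone, was proved by Rie\ss\ \cite{Ri} in the presence of an isotropic divisor and by Floccari and Fu \cite{FF1} for $n=3$. The recent papers \cite{FF2,WW} on the Hodge conjecture work modulo homological equivalence.

Our starting point is the rank two lattice $N$ which defines the monodromy invariant of \cite{MP}. Following Bayer, Perry, Pertusi and Zhao (see \cite{Pe}), we view it as the lattice of a noncommutative abelian surface, on which $X$ is the Albanese fibre of a moduli space. We show that every cohomological relation among tautological classes holds modulo rational equivalence (Theorem \ref{thm:rigid}). A weight argument, completed by one explicit computation, shows that the top holomorphic forms do not detect the failure of a relation. Extension correspondences between moduli spaces then carry this information to the fundamental class.

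\section{Preliminaries}

\subsection{Noncommutative abelian surfaces}\label{sec:nc}
Fix a component of the moduli space of primitively polarized varieties of $K_n(A)$-type. By \cite{MP2}, the pairs $(X_0,H)$ with $X_0$ birational to some $K_n(A)$ are dense in it. For such a pair, $H$ lies in $v^\perp\subset\widetilde\Lambda=H^{2*}(A,\Z)$, where $v=(1,0,-n-1)$. Let $N$ be the saturation of $\langle v,H\rangle$, which is positive definite, and let $T=N^\perp$. By density we may assume that
\begin{equation}\label{eq:gen}
\text{$T$ contains no nonzero Hodge class of square $\ge -c$,}
\end{equation}
where $c$ is as large as we need in terms of $N$.

The next construction is due to Bayer, Perry, Pertusi and Zhao. Since their paper has not appeared, we include the argument.

\begin{lem}\label{lem:family}
There are a smooth pointed fourfold $(B,0)$ and a smooth proper $B$-linear category $\cC$, with Serre functor $[2]$ and an involution $\iota$, whose fibre at $0$ is $(D^b(A),(-1)^*)$. The lattice $N$ remains of Hodge type, the period map of $T$ is \'etale, and simple objects with class in $N$ are unobstructed over $B$.
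\end{lem}
\begin{proof}
Let $S$ be the Kummer surface of $A$. By \cite{BKR,El}, $D^b(A)$ is the equivariant category of $D^b(S)$ for an involution $\tau$. The invariant part of the rational Mukai lattice of $S$ is $\widetilde\Lambda(2)_\Q$. The orthogonal complement of $T$ in the Mukai lattice of $S$ has signature $(2,16)$ and length at most $6$, so it contains a hyperbolic plane \cite[Corollary 1.13.5]{Ni}. Replacing $S$ by a Fourier--Mukai partner, we may assume $T_\Q\subset H^2(S,\Q)$.

Let $\mathcal S\to B$ be a versal family in which $T^\perp$ remains algebraic. It is projective by \eqref{eq:gen}. As $\tau$ is the identity on $T$, its cohomological action remains a Hodge isometry. Hence its kernel deforms \'etale locally \cite{HMS,AT}, uniquely since $HH^1(S)=0$. The group action extends by \cite[\S3]{BP}. Let $\cC$ be the equivariant category, with the dual involution $\iota$.

The obstructions of a simple object $E$ lie in $\Ext^2(E,E)=\C$. By Serre duality, the trace of the underlying complex on the $K3$ surface is injective on this line. The trace of an obstruction vanishes because the determinant of that complex deforms.
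\end{proof}

For $w\in N$ put $n_w=w^2/2-1$. We write $W(E,F)=\RHom(E,F)[1]$. Universal families may be twisted by Brauer classes. Their Chern characters are defined up to a factor $e^\zeta$ with $\zeta\in CH^1$, which we call a \emph{twist}.

\begin{prop}\label{prop:moduli}
Let $\Sigma\subset N$ be a finite set of primitive vectors, and let $c$ be large. For very general $b$ near $0$, the category $C=\cC_b$ has the following properties.
\begin{enumerate}
\item[(i)] $J=\mathrm{Aut}^0(C)$ is an abelian fourfold, on which $\iota$ acts by $-1$. The universal autoequivalence induces an equivalence $D^b(J,\beta)\cong\mathrm{Fun}(C,C)$ for some Brauer class $\beta$.
\item[(ii)] For $w\in\Sigma$ there is a smooth projective moduli space $M(w)$ of simple objects of class $w$, with no nonzero morphisms between distinct ones, preserved by $J$ and $\iota$. It is a finite quotient $(K(w)\times J)/\Gamma_w$, where $K(w)$ is irreducible holomorphic symplectic of dimension $2n_w$, or a point.
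\item[(iii)] Let $w,w'\in\Sigma$ be a basis of $N$ with $w+w'\in\Sigma$. Up to even shifts and to exchanging $w$ and $w'$, the complexes $W(E,E')$ for $(E,E')\in M(w)\times M(w')$ lie in degrees $0$ and $1$, and all nonsplit extensions of $E$ by $E'$ lie in $M(w+w')$.
\item[(iv)] If $v\in\Sigma$, then $K(v)$ is a very general member of the given component, and $\Gamma_v=\Gamma$.
\end{enumerate}
\end{prop}
\begin{proof}
At $b=0$ use a Bridgeland stability condition whose central charge is the pairing with a vector of $N_\C$. The class $u=u_N+u_T$ of a stable object satisfies $u^2\ge0$, so $-u_T^2\le u_N^2$. By \eqref{eq:gen}, stable objects of bounded mass therefore have class in $N$. So semistable objects with class in $\Sigma$ are stable, and (ii) holds by \cite{Yo}. The description of the movable cone in \cite[Theorem 1.2]{Yo} gives $K(v)\cong X_0$. Statement (i) holds with $J=A\times\hat A$ by \cite{Or}.

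For (iii), arrange that the phases satisfy $\phi'<\phi<\phi'+1$ (compare \cite{LLPZ}). The amplitude follows from stability and Serre duality. The stable factors of an extension have classes in $\mathbb Nw+\mathbb Nw'$. An unstable extension thus has a stable subobject of class $w$. This maps isomorphically to $E$ and splits the extension.

By Lemma \ref{lem:family}, the relative moduli space of simple objects is smooth over $B$ along $M(w)$. The polarization of $M(w)$ comes from $w^\perp\cap N$, so it deforms. By Grothendieck existence and Artin approximation, $M(w)$ extends to a smooth projective family over an \'etale neighbourhood of $0$. The group $\mathrm{Aut}^0(\cC/B)$ is smooth over $B$ \cite[Lemma 8.10]{HP}, and its fibre at $0$ is an abelian variety, so it is an abelian scheme near $0$. The remaining assertions persist under small deformations. For the last part of (iii), this uses that the scheme of nonsplit extensions is proper over $B$.
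\end{proof}

\subsection{Abelian motives}
Let $\mathcal M$ be the rigid pseudo-abelian category of Chow motives generated by $\h(J)$. Its numerical quotient is the category of $\frac12\Z$-graded representations of a reductive group $G\subset GL(H^1(J))$ in which $-1$ acts by the parity. Here $H^j$ has degree $j/2$, and $G$ contains the Hodge group. By O'Sullivan \cite{OS}, the quotient functor has a tensor section $s$, which lifts $H^*(J)$ to the algebra $\h(J)$ with its canonical decomposition.

For a smooth projective variety $Y$ put
\[R(Y)=\bigoplus_{U\ \mathrm{simple}}\Hom(sU,\h(Y))\otimes_{\End U}U,\qquad R=R(\mathrm{pt}).\]
This is a graded supercommutative $G$-algebra, and $R(Y)^G=CH^*(Y)$. We have $R=\Q\oplus\m$, where the ideal $\m$ is the sum of the nontrivial isotypic components. If $\h(Y)\in\mathcal M$, then $R(Y)\cong H^*(Y)\otimes R$ as a graded $G$-equivariant $R$-module. For such varieties the K\"unneth formula holds over $R$, and correspondences are the same as equivariant $R$-linear maps. To obtain a multiplicative decomposition it thus suffices to find an isomorphism as above which respects products.

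Nakayama's lemma holds for finitely generated equivariant modules. Indeed, if $P=\m P$, the annihilator of $P$ meets $1+\m$ and is $G$-stable, so it contains $1$.

\section{Tautological classes}

\subsection{The Chern character}
Put $V=H_1(J,\Q)$. In statements involving the operation $\vee$, which multiplies elements of degree $k$ by $(\sqrt{-1})^{2k}$, we extend scalars to $\C$.

\begin{lem}\label{lem:spin}
The space $V$ has a nondegenerate invariant quadratic form, with a $G$-equivariant spinor module $\Sp=\Sp^+\oplus\Sp^-$ such that $\Sp^+=N_\Q\oplus T_\Q$ and $G=\Spin(T)$. Every family $\cE$ of objects of $C$ over $Y$ has an additive Chern character $\ch(\cE)\in(\Sp\otimes R(Y))^G$, and:
\begin{enumerate}
\item[(i)] up to a twist, the universal autoequivalence acts by $e^\theta$, where $\theta\in H^1(J)\otimes V$ is the canonical element;
\item[(ii)] $\iota$ acts by $\pm1$ on $\Sp^\pm$;
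\item[(iii)] $\ch W(\cE,\cE')=(\ch(\cE)^\vee,\ch(\cE'))$ for a $\Spin(V)$-invariant form on $\Sp_\C$ extending the Mukai pairing, and this expression is invariant under $e^\theta$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix an object $F$ with $\chi(F,F)\neq0$. Define $\Phi:C\to\mathrm{Fun}(C,C)=D^b(J,\beta)$ by $\Phi(E)=\RHom(F,-)\otimes E$, and let $\Psi$ be evaluation at $F$. Then $\Psi\Phi=\RHom(F,F)\otimes-$, so $\Phi\Psi/\chi(F,F)$ is an idempotent of $R(J)$, not necessarily homogeneous. Let $P$ be its image and put $\ch(\cE)=\ch(\Phi\cE)$. Endofunctors of $C$ act on $P$. The cohomological realization $\Sp=P/\m P$ is locally constant in $b$, and equals $H^*(A)$ at $b=0$.

Let $t(a)\in\End(P)\otimes H^*(J)$ be the class of the universal autoequivalence. We have $t(a)t(a')=e^{\ell(a,a')}t(a+a')$ for a divisor class $\ell$ vanishing on both axes, that is, $\ell\in H^1(J)\otimes H^1(J)$. Twisting $t$ by a symmetric divisor, we arrange $\ell(a,a)=0$. Twisting by $\mathrm{Pic}^0(J)_\Q$, we arrange $\iota t(a)\iota=t(-a)$. Now $t(2a)=t(a)^2$, so $\log t$ lies in $H^1(J)\otimes\End(P)$. Its coefficients satisfy the Clifford relations for the form $\ell$.

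At $b=0$ this is the usual spinor action of $H_1(A\times\hat A)$ on $H^*(A)$. So the Clifford algebra is $\End(\Sp)$, and $P=\Sp\otimes L$ for an equivariant projective module $L$ with $L/\m L=\Q$. An invariant lift of the generator gives $L\cong R$. This proves (i). The involution $\iota$ anticommutes with $V$, so it is the parity operator times an element of $R^G=\Q$. This element is $1$ because $\iota$ fixes $N$.

Since $\RHom(\Phi E,\Phi E')=\RHom(E,E')\otimes\RHom(F,F)$, Riemann--Roch on $J$ expresses $\ch W$ through a $G$-invariant sesquilinear form on $\Sp\otimes R$. Invariance under $t$ prescribes the adjoints of the Clifford generators. This determines the form up to a factor in $R^G$, so the form has constant coefficients, which gives (iii).

Finally, $G$ acts on $\Sp$ by even automorphisms which normalize $V$ and fix $N$. Hence $G\subset\Spin(T)$. Equality holds because $T$ has Hodge group $SO(T)$.
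\end{proof}

All the maps from tautological algebras defined below are defined over $\Q$. We study their kernels over $\C$. The next lemma is a case of the generalized Bloch conjecture, proved as in \cite{Vi}.

\begin{lem}\label{lem:level}
If the representation of highest weight $(\lambda_1,\lambda_2,\lambda_3)$, with $\lambda_1\ge\lambda_2\ge|\lambda_3|$, occurs in the degree $d$ part of $R$, then $d\le\lambda_1$.
\end{lem}
\begin{proof}
As a representation of $G_\C=SL_4$, the space $H^1(J)$ is the sum of the standard representation and its dual. So the given representation and its dual occur in $H^1(J)^{\otimes2\lambda_1}$. The multiplicity space is therefore a summand of $CH^{\lambda_1+d}(\h^{2\lambda_1}(J^{2\lambda_1}))$. On an abelian variety $CH^i(\h^j)=0$ for $i>j$ \cite{B86}.
\end{proof}

\subsection{Generators}
Consider series $x=w+x_{1/2}+x_1+\cdots$, where $x_k$ has degree $k$ and takes values in $\Sp^+$ or $\Sp^-$ according to the parity of $2k$. Since $w^2\ne0$, the map $V\to\Sp^-$ given by acting on $w$ is bijective. Hence we can write uniquely
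\[x=e^\zeta e^\theta y,\qquad y_{1/2}=0,\quad (y_1,w)=0.\]
Let $D_w$ be the free supercommutative algebra on the coordinates of $y$. Its generators form a copy of $w^\perp$ in degree $1$ and a copy of $\Sp^\pm$ in each degree $k\ge3/2$. The twist-invariant polynomial functions of $x$ form the algebra $\widetilde D_w=D_w\otimes H^*(J)$.

\begin{lem}\label{lem:taut}
The motive $\h(K(w))^{\Gamma_w}$ lies in $\mathcal M$, and the universal family defines a surjection of graded $G$-algebras
\[D_w\otimes R\longrightarrow R(K(w))^{\Gamma_w}.\]
Its kernel $\cK_w$ is stable under the parity automorphism of $D_w$. The kernel of $\widetilde D_w\otimes R\to R(M(w))$ is $\cK_w\otimes H^*(J)$.
\end{lem}
\begin{proof}
We have $\Sp^-\cong H^1(J)$ and $T\subset H^2(J)$. So the components of $\ch(\cE)$ of degree $\le0$ along these summands are cycles of codimension $\le0$ and $\le1$ on $M(w)\times J$, lying in $\h^1(J)$ and in the summand $T$ of $\h^2(J)$. Such cycles vanish. Thus $\ch(\cE)$ is a series of the above form.

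By Proposition \ref{prop:moduli}(ii), Markman's formula \cite{Ma,MZ} applies: the diagonal of $M(w)$ is $c_{w^2+2}(W(\cE,\cE))$, for any twist. By Lemma \ref{lem:spin}(iii), the identity of $\h(M(w))$ then factors through the tautological classes, as in \cite{Bu}. This gives surjectivity for $M(w)$ and shows that its motive lies in $\mathcal M$.

Now $R(M(w))=R(K(w))^{\Gamma_w}\otimes H^*(J)$. By Lemma \ref{lem:spin}(i), the coordinates of $y$ are pulled back from $K(w)$. Those of $\theta$ are the generators of $H^*(J)$ up to constants in $R$, because $K(w)$ is simply connected. The parity statement follows from the action of $\iota$.
\end{proof}

Reducing modulo $\m$, we get $H_w:=H^*(K(w))^{\Gamma_w}=D_w/I_w$ for a homogeneous ideal $I_w$. By Poincar\'e duality we regard elements of $H_w$ as linear forms on $D_w$.

\subsection{Extensions}
For a class $W$ of rank $r$ put
\[c_z(W)^{-1}=z^{-r}\exp\Big(-\frac{\ch_1W}{z}+\frac{\ch_2W}{z^2}-\frac{2\ch_3W}{z^3}+\cdots\Big).\]
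This is the inverse of the Euler class of $W$ twisted by a line bundle of class $z$. For a basis $w,w'$ as in Proposition \ref{prop:moduli}(iii), define $\Theta^*:\widetilde D_{w+w'}\to\widetilde D_w\otimes\widetilde D_{w'}$ by
\begin{equation}\label{eq:hall}
(\Theta^*f)(x,x')=\Res_z\, f(x+e^zx')\,c_z(W(x,x'))^{-1},
\end{equation}
where $\ch W(x,x')=(x^\vee,x')$. This residue is the one defining Joyce's Lie bracket \cite{Jo}.

\begin{lem}\label{lem:hall}
The map $\Theta^*$ descends to $R(M(w+w'))\to R(M(w)\times M(w'))$.
\end{lem}
\begin{proof}
By Serre duality, exchanging $w$ and $w'$ changes only a sign. So we may represent $W(\cE,\cE')$ by a map $W^0\to W^1$ of twisted bundles. Nonsplit extensions are parametrized by the zero scheme of a section of $W^1(1)$ on $\mathbb P(W^0)$, and this scheme maps to $M(w+w')$. Its localized top Chern class defines a correspondence. The universal extension has class $\cE+\cE'(1)$. By the projective bundle formula, the correspondence acts on tautological classes by \eqref{eq:hall}.
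\end{proof}

\section{Rigidity of the tautological relations}

Any primitive $v\in N$ is part of a basis $(v,h)$ with $0\le(v,h)\le v^2/2$. We take $\Sigma$ to consist of the primitive vectors with both coordinates in $[-2,2]$. This section proves the following.

\begin{thm}\label{thm:rigid}
Suppose that $v^2\ne4$ and that $h^2$ is large in terms of $v^2$. Then $\cK_v=I_v\otimes R$.
\end{thm}

We first carry out two computations with holomorphic forms. We then show that top forms generate the fundamental class, and conclude by a weight argument.

\subsection{Holomorphic forms}
The Hodge decomposition $V_\C=E\oplus E^\vee$ identifies $\Sp_\C$ with $\bigwedge^*E$, and $\bigwedge^2E$ with $N_\C\oplus T^{1,1}$. Let $\theta_i,\theta'_i$, $1\le i\le4$, be odd coordinates on $E$ and $E^\vee$. Let $s,s'$ be even coordinates on $\bigwedge^4E$ and $\bigwedge^0E$. For $u,u'\in\bigwedge^2E$ we have
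\begin{align*}
x&=e^\theta(u+s)=u+\theta u+(s+\omega_u),\\
x'&=e^{\theta'}(u'+s')=u'+\theta'u'+(s'+\omega'_{u'}),
\end{align*}
where $\omega_u$ and $\omega'_{u'}$ are quadratic in $\theta$ and $\theta'$. We identify $u$ with $\omega_u$. The coordinates can be scaled so that $(\theta_1\theta_2,\theta_3\theta_4)=1$, so that $\omega_u=\theta_i\theta_j$ gives $\omega'_u=\theta'_l\theta'_k$ for every even permutation $ijkl$, and so that
\begin{equation}\label{eq:pair}
(x^\vee,x')=(u,u')-\sum_i\frac{\partial\omega_u}{\partial\theta_i}\frac{\partial\omega'_{u'}}{\partial\theta'_i}+(s+\omega_u)(s'+\omega'_{u'}),
\end{equation}
with left derivatives. Indeed, $SL(E)$-invariance gives the last two terms up to constants, and scaling $\theta'$ normalizes the first of them. For $u=\theta_1\theta_2$, $u'=\theta_3\theta_4$ and $s=s'=0$, the pairing is a diagonal matrix coefficient of $e^{-\theta}e^{\theta'}$ on the exterior algebra. It therefore factors as $(1+\theta_1\theta'_1)(1+\theta_2\theta'_2)$, which fixes the other constant.

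We identify $N_{\mathbb R}$ with $\C$ so that $w^2=2|w|^2$. We choose the basis of $E$ so that $\omega_w=w\theta_1\theta_2+\bar w\theta_3\theta_4$ for $w\in N$. For $u=w$ and $u'=w'$ put
\begin{align*}
\psi&=(w\theta_1,w\theta_2,\bar w\theta_3,\bar w\theta_4),& S&=s+\psi_1\psi_2/w+\psi_3\psi_4/\bar w,\\
\psi'&=(\bar w'\theta'_1,\bar w'\theta'_2,w'\theta'_3,w'\theta'_4),& S'&=s'+\psi'_2\psi'_1/\bar w'+\psi'_4\psi'_3/w'.
\end{align*}
Then \eqref{eq:pair} reads $(w,w')+\sum\psi_i\psi'_i+SS'$. The functions $\psi$ and $S$ are additive in $x$ and invariant under twists. We call $x$ a \emph{holomorphic point} and $x'$ an \emph{antiholomorphic point}.

Let $\sigma,\bar\sigma\in D_w$ be the generators corresponding to $s,s'$. Up to scalars they give the symplectic form of $K(w)$ and its conjugate. As linear forms on $\widetilde D_w$, the classes in $\sigma^i\bar\sigma^{n_w}\otimes H^{*,4}(J)$ are given by evaluating at a holomorphic point and extracting the coefficients of the monomials $s^{n_w-i}\psi_I$. The conjugate statement holds for antiholomorphic points.

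In the next two lemmas, $(v,h)$ is any basis of $N$ with $r=(v,h)\ge1$. We put
\[\mu=n_v+1,\qquad \nu=n_h+1,\qquad \gamma=h/v\notin\mathbb R,\]
so that $\gamma\bar\gamma=\nu/\mu$ and $\gamma+\bar\gamma=r/\mu$. Take a holomorphic point of class $v$ with coordinates $(s,\psi,S)$, a holomorphic point of class $h$ with coordinates $(t,\eta,S_h)$, and an antiholomorphic point of class $-h$ with coordinates $(s',\psi',S')$.

Let $f\in\widetilde D_v$ be a polynomial in $\sigma$ and $\psi$. Apply \eqref{eq:hall} for $(v+h,-h)$ and then for $(v,h)$, and evaluate at these three points. By homogeneity we may set the first residue variable equal to $1$. Put $u=1-z$. In the relevant degree, the result is the coefficient of $z^{r-1}$ in
\begin{equation}\label{eq:double}
u^{2\nu}\exp\Big(\rho S'-\sum\kappa_i\psi'_i\Big)\,f,\qquad \rho=S+\frac{S_h}{u^2},\quad\kappa=\psi+\frac\eta u.
\end{equation}
Here $f$ is evaluated at $\psi+\eta$ and at
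\[\sigma=S+S_h-(\psi_1+\eta_1)(\psi_2+\eta_2)/v-(\psi_3+\eta_3)(\psi_4+\eta_4)/\bar v.\]
We write $\rho_0=s+t/u^2$ and $\partial=\partial/\partial t$.

\begin{lem}\label{lem:mix}
Assume $n_v\ge2$ and $r<2\min(n_v,n_h+2)$, and let $f=\sigma^{n_v-1}(\bar h\psi_1\psi_2-h\psi_3\psi_4)$. Then the coefficient of
$z^{r-1}s^{n_v}t^{n_h}s'^{\,n_h}\prod\eta_i\prod\psi'_i$ in \eqref{eq:double} is nonzero.
\end{lem}
\begin{proof}
Set $\psi=0$, $X_1=\eta_1\eta_2$ and $X_2=\eta_3\eta_4$. Then
\[\rho=\rho_0+\frac{X_1/h+X_2/\bar h}{u^2},\qquad \sigma=s+t+\frac{(1-\gamma)X_1}{h}+\frac{(1-\bar\gamma)X_2}{\bar h}.\]
Up to a nonzero constant, extracting the primed variables turns the exponential into
\[\rho^{\nu-1}(X_1/u^2-\rho/\bar h)(X_2/u^2-\rho/h).\]
Put $\varphi=(s+t)^{n_v-1}$. The first term of $f$ contributes
\[\nu^{-1}\big(\rho_0^\nu\varphi/u^2+(1-\bar\gamma)\rho_0^{\nu+1}\partial\varphi\big)\]
to the coefficient of $X_1X_2$. The second contributes the negative of this, with $\gamma$ in place of $\bar\gamma$. The sum is $\nu^{-1}(\gamma-\bar\gamma)\rho_0^{\nu+1}\partial\varphi$. So the required coefficient is a nonzero multiple of
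\[\sum_{j\ge2}\binom{\nu+1}{j}\binom{n_v-2}{j-2}\binom{2j-2}{r-1}.\]
All terms are nonnegative, and the one with $j=\min(n_v,n_h+2)$ is positive.
\end{proof}

Let $a\in T^{1,1}$ be the vector with $\omega_a=\theta_1\theta_3$, so that $\omega'_a=\theta'_2\theta'_4$. Let $\eps$ be an even variable of degree $1$ with $\eps^2=0$. \emph{Shifting} a point of class $w$ by $e_w\in\C$ means replacing $e^\theta(w+s)$ by $e^\theta(w+s+\eps e_wa)$, and likewise for antiholomorphic points.

\begin{lem}\label{lem:shift}
Shift the three points by $e$, $e'$ and $-e'$. Suppose that, in the iterated residue of $f=\sigma^\mu$, the coefficient of $s^{n_v}t^{n_h}s'^{\,n_h}$ vanishes identically in the odd variables. Then $e=e'=0$ in each of the following cases:
\begin{enumerate}
\item[(i)] $r\le\mu$, and $\nu$ is large in terms of $\mu$;
\item[(ii)] $r=2\nu\le2\mu$.
\end{enumerate}
\end{lem}
\begin{proof}
Set $\psi_2=\psi_4=\eta_2=\psi'_2=0$. In \eqref{eq:pair} we have $\eps^\vee=-\eps$. So the shifts add $\eps(e_w/w+e_{w'}/w')\psi_1\psi'_4$ to $\ch_2$ and $-\eps e_w\psi_1\psi_3S'/|w|^2$ to $\ch_3$. They do not change $f$. The exponent in \eqref{eq:double} thus acquires the term
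\[\eps\psi_1\Big[\Big(\frac ev+\frac{e'}h\Big)\psi'_4+\frac{2e}\mu\psi_3S'\Big]+\eps\eta_1\Big[\frac{2e'}{hu^2}\psi'_4+\frac{2e'}{\nu u^3}\eta_3S'\Big].\]
Extract the coefficient of $\psi_1\eta_1\psi'_1$ in the exponential, and then that of $s'^{\,n_h}\psi'_4\psi'_3$. Up to a nonzero multiple of $\eps$, we get
\[\Big(\frac e{vu}+\frac{e'(u-2)}{hu^2}\Big)\kappa_3\rho^{\nu-1}+\Big(\frac{2e\psi_3}{\mu u}-\frac{2e'\eta_3}{\nu u^3}\Big)Z,\]
where $Z=(\nu-1)\rho^{\nu-2}\kappa_3\kappa_4-\bar h\rho^{\nu-1}$. Now
\[\rho=\rho_0+\frac{\eta_3\eta_4}{\bar hu^2},\qquad\sigma=s+t+\frac{(1-\bar\gamma)\eta_3\eta_4}{\bar h}-\frac{\psi_3\eta_4}{\bar v}.\]
Put $P=\rho_0^{\nu-1}$ and $\varphi=(s+t)^\mu$. The coefficients of $\psi_3\eta_3\eta_4$ in $\kappa_3\rho^{\nu-1}f$, $\psi_3Zf$ and $\eta_3Zf$ are respectively
\[\frac{\partial(P\varphi)+\bar\gamma(u^{-1}-1)P\,\partial\varphi}{\bar h},\qquad(\bar\gamma-1)P\,\partial\varphi,\qquad-\bar\gamma P\,\partial\varphi-u\varphi\,\partial P.\]
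With $Q=(t+u^2s)^{\nu-1}$, the total multiplied by $u^{2\nu}$ is
\[e\Big[\frac{\gamma u}\nu\partial(Q\varphi)+\frac{1-3u+2\bar\gamma u}\mu Q\,\partial\varphi\Big]+e'\Big[\frac u\nu\partial(Q\varphi)+\frac{(3-u)\bar\gamma-2}\nu Q\,\partial\varphi\Big].\]
Put $b_j=\binom{n_v}j\binom{n_h}j$ and
\[U_0=\sum b_j\binom{2j}{r-1},\quad U_1=\sum b_j\binom{2j+1}{r-1},\quad U_2=\sum\frac{b_j}{j+1}\binom{2j+1}{r-1}.\]
The coefficient of $z^{r-1}s^{n_v}t^{n_h}$ gives the equation $Fe+F'e'=0$, where
\[F=\gamma U_2+\frac{U_0-3U_1+2\bar\gamma U_1}\mu,\qquad F'=U_2+\frac{(3U_0-U_1)\bar\gamma-2U_0}\nu.\]
Exchanging the indices $(1,2)$ with $(3,4)$ gives $\bar Fe+\bar F'e'=0$. It remains to see that $F'\ne0$ and that $F/F'$ is not real.

In case (i) the terms with $j=n_v$ dominate as $\nu\to\infty$. Hence $U_2/U_1=1/\mu+O(1/\nu)$ and $U_0=O(U_1)$. This gives $\mu F'/U_1=1+O(\nu^{-1/2})$ and $F/F'=\bar\gamma+O(1)$, while $|\mathrm{Im}\,\gamma|\to\infty$.

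In case (ii) we have $U_0=0$, $U_1=\nu U_2>0$ and $\gamma+\bar\gamma=2\gamma\bar\gamma$. Hence $F'=(1-\bar\gamma)U_2$ and $F=\gamma(1-2\bar\gamma)F'=-\bar\gamma F'$.
\end{proof}

\subsection{Generating the fundamental class}
We return to the basis $(v,h)$ of Theorem \ref{thm:rigid}. Let $\Sigma_0$ consist of $\pm v$ and $\pm h$, together with $\pm g=\pm(v+h)$ if $(v,h)=0$. Let $\Theta_*$ be the transpose of $\Theta^*$ on cohomology. Let $(L_w\subset H_w)_{w\in\Sigma}$ be the smallest family of Hodge-bigraded subspaces such that
\begin{itemize}
\item $\sigma^{n_w},\bar\sigma^{n_w}\in L_w$ for $w\in\Sigma_0$;
\item the family $L_w\otimes H^*(J)$ is closed under all the maps $\Theta_*$.
\end{itemize}

\begin{prop}\label{prop:gen}
We have $1\in L_w$ for all $w\in\Sigma_0$.
\end{prop}
\begin{proof}
We first show that $\sigma\bar\sigma^{n_w}\in L_w$ for $w\in\Sigma_0$. There is nothing to prove if $n_w=0$. If $(v,h)>0$, this is Lemma \ref{lem:mix} for the bases $\pm(v,h)$ and $\pm(h,v)$. Its hypotheses hold because $(v,h)\le n_v+1$, $n_v\neq1$ and $n_h$ is large.

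If $(v,h)=0$, Lemma \ref{lem:mix} for the basis $(g,v)$ gives the claim for $g$. Next evaluate \eqref{eq:hall} at a holomorphic point of class $g$ and an antiholomorphic point of class $-h$. The coefficient of $s'^{\,n_h}\psi'_2\psi'_4\psi'_3$ is a nonzero multiple of
\[\psi_2S^{n_h}(\psi_3\psi_4-S/h)f.\]
For $f=\sigma^{n_v-1}$, this has a nonzero coefficient on $s^{n_g-1}\psi_2$, since $n_g=n_v+n_h+1$. So the claim for $g$ implies it for $v$, and likewise for $h$. The negatives are treated in the same way.

Multiplication by the symplectic form of $M(w)$ and by its conjugate extends to an action of $\mathfrak{sl}_2\times\mathfrak{sl}_2$ on $H^*(M(w))=H_w\otimes H^*(J)$. This is the tensor product of the actions on the two factors. The map $\Theta_*$ commutes with the raising operators, because $S$ and $S'$ are additive. It preserves the Hodge bidegree measured from the middle, by \eqref{eq:hall}. Hence it is $\mathfrak{sl}_2\times\mathfrak{sl}_2$-equivariant.

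The Weyl element of $SL_2\times SL_2$ sends $\sigma^i\bar\sigma^j$ to a nonzero multiple of $\sigma^{n_w-i}\bar\sigma^{n_w-j}$. It permutes the generating lines of $(L_w)$, so it preserves this family. Thus $\sigma^{n_w-1}\in L_w$ for $w\in\Sigma_0$ with $n_w>0$.

Let $\Lambda$ be the lowering operator attached to $\sigma$. The subspaces $\{y\in L_w:\Lambda y\in L_w\}$ are closed under $\Theta_*$ by the Leibniz rule, and we have just seen that they contain the generators. By minimality, each $L_w$ is stable under $\Lambda$. Finally, $\Lambda^{n_w}\sigma^{n_w}$ is a nonzero multiple of $1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid}}
For $w\in\Sigma_0$ choose a graded $G$-equivariant splitting $D_w=H_w\oplus I_w$. By Nakayama's lemma, $H_w\otimes R\to R(K(w))^{\Gamma_w}$ is an isomorphism. So each element of $I_w$ has an image in $H_w\otimes\m$. Let $\fa\subset\m$ be the ideal generated by the coefficients of all these images, for $w\in\Sigma_0$. We must show that $\fa=0$.

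The ideal $\fa$ is graded and $G$-stable. It is finitely generated, because $\ch_k(\cE)=0$ for large $k$. By the parity statement of Lemma \ref{lem:taut}, it is generated by even elements.

Suppose $\fa\ne0$. Then $\fa/\m\fa$ has a nontrivial irreducible summand, of some degree $d$ and of integral highest weight $(\lambda_1,\lambda_2,\lambda_3)$. We have $\lambda_1\ge1$, and $d\le\lambda_1$ by Lemma \ref{lem:level}. Choose a maximal torus for which $\sigma$ has weight $(1,0,0)$ and the degree one generator $\alpha$ dual to $a$ has weight $(0,1,0)$. The summand has a weight of the form $(0,\lambda_1,*)$: it occurs in the $SO_4$-module generated by the extremal weight $(\lambda_2,\lambda_1,\lambda_3)$.

Choose a nonzero linear form on $\fa/\m\fa$ supported in this degree and weight. Let $R'$ be the quotient of $R$ by its kernel in $\fa$. Then $\fa R'=\C\eps$ with $\eps\ne0$ and $\m\eps=0$. Over $R'$, the ideal $\cK_w$ for $w\in\Sigma_0$ is spanned by elements
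\[f-\eps\,\delta(f),\qquad f\in I_w.\]
Here $\delta:I_w\to H_w$ is $D_w$-linear, lowers degrees by $d$ and weights by $(0,\lambda_1,*)$, and is nonzero for some $w\in\Sigma_0$.

Call a linear form $D_w\to R'$ \emph{admissible} if it kills $\cK_w$. By Lemma \ref{lem:hall}, admissible forms tensored with $H^*(J)$ are closed under the transpose of $\Theta^*$. For $w\in\Sigma_0$, a class in $H_w$ is admissible exactly when it pairs to zero with the image of $\delta$.

\smallskip
\emph{Claim: $\bar\sigma^{n_w}$ and $\sigma^{n_w}$ are admissible for $w\in\Sigma_0$.}

Write $k=n_w$. Suppose $f\in I_w$ is homogeneous and $\bar\sigma^k$ pairs nontrivially with $\delta(f)$. Then $f$ has degree $k+d$ and weight $(k,\lambda_1,*)$. For each generator of $D_w$, the sum of the first two coordinates of the weight is at most the degree, with equality only for $\sigma$ and $\alpha$. Since $d\le\lambda_1$, we get $d=\lambda_1$ and $f\in\C\sigma^k\alpha^d$. The same holds with $\sigma$ and $\bar\sigma$ exchanged.

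The elements $\sigma^k\alpha$ and $\bar\sigma^k\alpha$ lie in $I_w$ by their Hodge types. If $d\ge2$, then $\delta(\sigma^k\alpha^d)=\alpha\,\delta(\sigma^k\alpha^{d-1})$, which is killed by $\bar\sigma^k$. So only the case $d=\lambda_1=1$ remains.

In that case degrees and weights give
\[\delta(\sigma^k\alpha)=e_w\sigma^k,\qquad\delta(\bar\sigma^k\alpha)=e_w\bar\sigma^k,\qquad\delta(\sigma^{k+1})=0.\]
The two constants agree, as one sees by computing $\delta(\sigma^k\bar\sigma^k\alpha)$ in two ways. Also $e_{-w}=-e_w$, since $M(-w)$ is obtained from $M(w)$ by the shift $[1]$. It follows that extracting the coefficient of $s^k$, or of $s'^{\,k}$, at a point shifted by $e_w$ is admissible. Iterated residues of these forms are admissible too, so they kill $\sigma^{n_w+1}$ for $w\in\Sigma_0$.

This is the hypothesis of Lemma \ref{lem:shift}. If $(v,h)>0$, apply its case (i) to $(v,h)$. If $(v,h)=0$, apply its case (ii) to $(g,v)$ and $(g,h)$. We find that all $e_w$ vanish, which proves the claim.

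\smallskip
The admissible classes form bigraded subspaces of the $H_w$, $w\in\Sigma$, so they contain the $L_w$. By Proposition \ref{prop:gen}, the class $1$ is admissible for every $w\in\Sigma_0$. Admissible classes form an ideal of $H_w$, so all classes are admissible. Hence $\delta=0$ for every $w\in\Sigma_0$, a contradiction.\qed

\section{Applications}

\subsection{Proof of Theorem \ref{thm:quot}}
Let $X=K(v)$ be as in Proposition \ref{prop:moduli}. The vector $v^2h-(v,h)v$ is a multiple of $H$, so $h^2\ge q(H)/(2n+2)^2$. Hence Theorem \ref{thm:rigid} applies when $q(H)$ is large. It gives an isomorphism of graded $G$-algebras
\begin{equation}\label{eq:iso}
H^*(X)^\Gamma\otimes R\cong R(X)^\Gamma,
\end{equation}
defined over $\Q$. The summands $H^j(X)^\Gamma\otimes R$ give a multiplicative decomposition. The tangent bundle of $M(v)$ has class $W(\cE,\cE)+2$ on the diagonal. So $c_i(X)$ is the image of an element of degree $i$ of $D_v$, and lies in $CH^i(\h^{2i})$.

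The conclusion consists of finitely many identities between cycles. They hold on a very general member of the component, hence on the geometric generic member. By specialization they hold on every member.\qed

\subsection{The non-invariant part}
From now on $p=n+1$ is prime and $X=K(v)$ is very general. Each $\gamma\ne1$ in $\Gamma$ has finitely many fixed points on $X$, which $\Gamma$ permutes transitively. The non-invariant cohomology lies in degree $2n$ and contains each nontrivial character once. Both facts can be read off on $K_n(A)$, the second from \cite{GS}.

The next proof uses an equivariant kernel of the kind deformed in \cite{DWZ}.

\begin{lem}\label{lem:tate}
The complement of $\h(X)^\Gamma$ in $\h(X)$ is a sum of copies of $\Q(-n)$.
\end{lem}
\begin{proof}
Let $Y=K_n(A)$, $Y'=K_n(\hat A)$ and $\Gamma'=\hat A[p]$. Let $A_0\subset A^p$ and $\hat A_0\subset\hat A^p$ be the sum-zero subgroups. The dual of $A_0$ is $\hat A_0/\Gamma'$. Mukai's equivalence and \cite{BKR,Ha} therefore give
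\[D^b(Y)\cong D^b([Y'/\Gamma']).\]
The kernel $U$ is obtained by pushing forward the Poincar\'e bundle from the product of the two isospectral schemes and taking $\mathfrak S_p$-invariants. It is a vector bundle, because these schemes are finite and flat over $Y$ and $Y'$. Translation by $\Gamma$ changes only its $\Gamma'$-linearization, so $\mathcal End\,U$ is $\Gamma\times\Gamma'$-equivariant.

The space $\Ext^2(U,U)^{\Gamma'}\cong HH^2(Y)$ has dimension $7$. Its trace part $H^2(\mathcal O_{Y\times Y'})$ has dimension $2$. We claim that the obstruction map
\[H^1(T_{Y'})\longrightarrow H^2(\mathcal End_0U)^{\Gamma'}\]
between spaces of dimension $5$ is injective. Suppose the obstruction of $\xi$ is $(b+b')\,\mathrm{id}_U$, with $b\in H^2(\mathcal O_Y)$ and $b'\in H^2(\mathcal O_{Y'})$. Restricting to $Y\times\{y'\}$ gives $b=0$. Then $\xi-b'\in HH^2([Y'/\Gamma'])$ acts as zero on the kernel of an equivalence \cite{To}, so $\xi=0$.

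Hence, along any deformation of $Y$, we can cancel the obstructions order by order by adjusting the deformation of $Y'$. By Artin approximation, for $X$ near $Y$ there is a deformation $X'$ of $Y'$ such that $\mathcal End\,U$ deforms equivariantly to $X\times X'$. We still write $U$ for the twisted bundle. The manifold $X'$ maps with finite fibres to a moduli space of simple twisted sheaves on $X$. So it is Moishezon, hence projective.

The $\Gamma'$-invariant part of the convolution of $U^\vee$ and $U$ along $X'$ remains a shifted line bundle on the diagonal of $X$. Compute its Chern character by averaging the Lefschetz--Riemann--Roch formula over $\Gamma'$. The identity element contributes a $\Gamma\times\Gamma$-invariant cycle. The other elements have isolated fixed points, so they contribute sums of exterior products. The projector onto the non-invariant part is therefore a sum of exterior products. Its image is a sum of Tate motives, whose weight is given by cohomology.
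\end{proof}

\begin{lem}\label{lem:fixed}
Suppose $q(H)$ is large, and let $x\in X$ be fixed by some $\gamma\ne1$ in $\Gamma$. Then every generator of $D_v$ restricts to zero in $R(x)=R$.
\end{lem}
\begin{proof}
The element $\gamma\in A[p]$ extends to a torsion section of $\mathrm{Aut}^0(\cC/B)$. By \cite[\S3]{BP}, the dihedral group generated by $\gamma$ and $\iota$ acts on $\cC$ \'etale locally. The $\gamma$-equivariant category $\cC'$ deforms $D^b(A/\gamma)$, and has the properties of Lemma \ref{lem:family} by the same trace argument.

Its lattice $N'$ contains $v'=(1,0,-1)$, which the forgetful functor $\pi^*:C'\to C$ sends to $v$. The ratio of the discriminants of $N$ and $N'$ is bounded in terms of $p$. So Theorem \ref{thm:rigid} applies to $v'$. As $K(v')$ is a point, it says that every $E'\in M(v')$ has $\ch(E')=e^\zeta e^\theta v'$.

The autoequivalences in $J$, equipped with a commutation isomorphism with the action of $\gamma$, form a finite cover of $J$. This cover acts on both categories and is isogenous to $\mathrm{Aut}^0(C')$. So $\pi^*:\Sp'\otimes R\to\Sp\otimes R$ intertwines the Clifford generators up to additive constants coming from a twist. These constants vanish because $\pi^*$ commutes with $\iota$. By Schur's lemma and $R^G=\Q$, the map $\pi^*$ has constant coefficients. Thus $\ch(\pi^*E')=e^\zeta e^\theta v$, and all generators of $D_v$ vanish at $\pi^*E'$. Finally, $x$ is a $J$-translate of $\pi^*E'$.
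\end{proof}

\subsection{Proof of Theorem \ref{thm:prime}}
Enlarge $d(n)$ so that Lemma \ref{lem:fixed} applies. By specialization we may assume that $X$ is very general. We add the non-invariant motive to $\h^{2n}$ and check multiplicativity over $\C$. By Lemma \ref{lem:tate},
\[R(X)=R(X)^\Gamma\oplus\bigoplus_{\chi\ne1}Rz_\chi,\qquad z_\chi\in CH^n(X)_\C.\]
A generator $f$ of $D_v$ acts on $z_\chi$ by an element $f_\chi\in R$ of the same degree, and $f\mapsto f_\chi$ is $G$-equivariant. By \eqref{eq:iso}, multiplication by $f$ has trace zero on $R(X)^\Gamma$. So the Lefschetz formula gives
\[\sum_{\chi\ne1}\chi(\gamma)f_\chi=\sum_{x\in X^\gamma}f(x)\quad(\gamma\ne1),\qquad\sum_{\chi\ne1}f_\chi=\int_Xf\,c_{2n}(X).\]
The right hand sides vanish, by Lemma \ref{lem:fixed} and by \eqref{eq:iso}. Hence $f_\chi=0$ for all $\chi$. In other words, $H^{>0}(X)^\Gamma$ kills every $z_\chi$.

It remains to consider $z_\chi z_{\chi'}$. If $\chi\chi'\ne1$, this product lies in $CH^{2n}(\Q(-n))_\C=0$. If $\chi\chi'=1$, it is an element of $R(X)^\Gamma$ killed by $H^{>0}(X)^\Gamma$. By \eqref{eq:iso} and Poincar\'e duality, it lies in $H^{4n}(X)\otimes R$, as required.\qed

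\begin{proof}[Proof of Corollary \ref{cor}]
Part (i) follows from the two theorems, since $CH^1(X)$ injects into cohomology. For (ii), the projector onto $\h^0$ is $o\times X$ for a $0$-cycle $o$ of degree one. The modified diagonal is the morphism $(\h^{>0})^{\otimes(2n+1)}\to\Q(-2n)$ given by multiplying and integrating. As $\h^1=0$, the product lands in degrees at least $4n+2$, so it vanishes.
\end{proof}

\end{document}
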